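\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\title{\bf Nonnested model selection based on\\ complex-weighted likelihood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We propose a test of whether two regression models fit equally well, for models whose number $k$ of parameters may be as large as $n/(\log n)^3$. The models may be nested, overlapping or nonnested, both may be misspecified, the loss need not be quadratic, and the distribution of the regressors is unknown. The test refits both models with random complex weights whose moments of order two and higher vanish. This removes the overfitting bias to all orders, whereas the usual trace correction can fail once $k\gg n^{2/3}$. The imaginary parts of the refitted losses supply the standard error. We prove that the test controls asymptotic size uniformly without a pretest, and that it is asymptotically chi-squared whenever its standard error exceeds an explicit floor. In a Gaussian benchmark its local power is minimax optimal, including the constant, across the transition from degenerate to nondegenerate comparisons.
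\end{abstract}

\section{Introduction}

An analyst who has fitted two imperfect models wants to know which is closer to the truth, and whether the observed difference in fit could be chance. The question is hardest when the models are large. Each fitted likelihood is then inflated by overfitting, by far more than its standard error. If the models make similar predictions, the standard error also changes its order. A usable test has to handle both effects without knowing which situation it faces.

Formal comparison of separate families began with Cox (1961). Vuong (1989) tested the hypothesis that two misspecified models are equally far from the truth. His statistic has different limits according to whether the two best approximations coincide. Shi (2015) and Schennach and Wilhelm (2017) gave one-step tests with uniform size control for a fixed number of parameters. The closest work to ours is Liao and Shi (2020), who let the dimension grow, subtract an estimate of the leading bias, and add a second-order term to the variance. Hahn et al.\ (2026) treat panel models with incidental parameters.

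Our starting point is Jiang, Jiang and Wang (2022). They sought a single chi-squared test for nested, overlapping and nonnested models, robust to heteroscedasticity and cheap to compute, and applied empirical likelihood to leave-one-out prediction errors. Their theorems concern spline regressions with $k=o(n^{1/4})$. They also require the variance of the loss difference to be bounded away from zero, which excludes models with the same best approximation. Bayle, Janson and Mackey (2026) show that cross-validated comparisons can be invalid in such cases.

Tests that correct only the leading bias face a dimension barrier. That bias has order $k/n$, and the next term has order $k^2/n^2$. In a degenerate comparison the standard error has order $\sqrt k/n$, so the next term dominates when $k\gg n^{2/3}$ (Example~\ref{ex:trace}). The same exponent appears for likelihood ratios in Portnoy (1988) and for jackknifed estimators in Lin et al.\ (2024). Results beyond it use additional structure. For quadratic loss, higher-order U-statistics estimate the best linear fit (Mukherjee, Newey and Robins, 2017; Kong and Valiant, 2018). Iterated bias correction applies to smooth functionals of a parameter with a nearly Gaussian estimator (Koltchinskii, 2022). Exact asymptotics are available for correctly specified logistic regression with Gaussian design (Sur, Chen and Cand\`es, 2019). To our knowledge, no test of Vuong's hypothesis is known to be valid for misspecified models of nearly linear dimension.

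We construct such a test. Like empirical likelihood, it reweights the observations by numbers that sum to one, but the numbers are complex. The resulting complex-weighted likelihood ratio (\textsc{cwlr}) test has the following properties.
\begin{itemize}
\item[(i)] It controls asymptotic size uniformly over nested, overlapping and nonnested pairs for all $k\le n/(\log n)^3$.
\item[(ii)] It allows misspecification, heteroscedasticity and non-quadratic losses. The design need not be Gaussian and its covariance is unknown.
\item[(iii)] It needs no formula for the bias or the variance.
\item[(iv)] In nondegenerate comparisons it behaves as if the best parameters of both models were known. In degenerate ones with growing $k$ it detects differences just above $\sqrt k/n$.
\item[(v)] Its local power attains a sharp minimax bound in a Gaussian benchmark.
\end{itemize}

Imaginary Gaussian noise was used to cancel normal measurement error by Stefanski (1989) and Novick and Stefanski (2002), and our variance estimator is analogous to that of Stefanski and Cook (1995). Here the perturbation acts on the weights and cancels sampling error of unknown law. To leading order the variance estimator is a bias-corrected jackknife (Efron and Stein, 1981; Matsushita and Otsu, 2021). The main new step is Lemma~\ref{lem:main}. It shows that the complex-weighted fit is nearly a martingale when observations replace the population one at a time, so no high-order expansion has to be written down.

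Section~\ref{sec:methods} describes the test and its limiting distributions. Section~\ref{sec:app} treats variable importance and optimality, and Section~\ref{sec:ex} gives examples. The results are theoretical, and we report no simulations. Conditions are in the Appendix and proofs in the Supplementary material that follows it.

\section{Methods}\label{sec:methods}

\subsection{Model comparison based on best-in-class risks}

Let $Z_1,\dots,Z_n$ be iid copies of $Z$. A model consists of a regressor $X=X(Z)$ and a loss $\ell(Z,X^\top\theta)$, such as a squared error or a negative log-likelihood. Let $\theta^*$ minimize $E\ell(Z,X^\top\theta)$. With primes denoting derivatives in the second argument, put
\[
\eta=X^\top\theta^*,\qquad \eps=\ell'(Z,\eta),\qquad H=E\{\ell''(Z,\eta)XX^\top\},\qquad S=\eps H^{-1/2}X .
\]
We compare two models $F$ and $G$, marked by subscripts. Their losses and regressors may differ. Their dimensions are $k_F$ and $k_G$, and $k=\max(k_F,k_G,1)$. The parameter of interest is
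\[
\Delta=Ed(Z),\qquad d(Z)=\ell_F(Z,\eta_F)-\ell_G(Z,\eta_G).
\]
Vuong's hypothesis is $H_0:\Delta=0$, and $\Delta>0$ means that $G$ is the better model. Under the conditions of Jiang, Jiang and Wang (2022), their difference of expected prediction errors agrees with $\Delta$ up to $o(n^{-1/2})$.

The difficulty of the comparison is governed by
\begin{equation}\label{eq:s}
s^2=\frac{\sigma^2}{n}+\frac{\omega^2}{2n^2},\qquad \sigma^2=\Var\{d(Z)\},\qquad \omega^2=Eh(Z_1,Z_2)^2,
\end{equation}
where $h(z,z')=S_G(z)^\top S_G(z')-S_F(z)^\top S_F(z')$. This two-term variance is the one used by Liao and Shi (2020). Under our conditions $\omega^2=O(k)$. The first term vanishes when the best approximations coincide.

\subsection{The CWLR test}

Let $\vartheta$ have density $(1+\cos\vartheta)/(2\pi)$ on $[-\pi,\pi]$, and put $w=2e^{\mathrm i\vartheta}$. Then
\begin{equation}\label{eq:w}
|w|=2,\qquad Ew=1,\qquad Ew^m=0\quad(m\ge2).
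\end{equation}
Hence $Ef(w)=f(0)+f'(0)$ for every $f$ holomorphic near the disc $|w|\le2$. An observation with weight $w$ therefore acts, on average, only through its first-order influence on the fit. Its repeated influence on itself, which causes overfitting, cancels at every order.

Draw iid weights $w_1,\dots,w_n$ independently of the data and put $p_i=w_i/\sum_jw_j$. For each model, let $\tilde\theta$ be a real starting value, normally the ordinary estimator. Let $\theta^w$ be the complex solution of
\begin{equation}\label{eq:fit}
\sum_{i=1}^np_iX_i\,\ell'(Z_i,X_i^\top\theta)=0,\qquad \max_i|X_i^\top(\theta-\tilde\theta)|\le r_n=(\log n)^{-1/4}.
\end{equation}
Transposes involve no conjugation. For a quadratic loss the equation is linear, and we drop the constraint. The weighted difference in fit is
\[
\Delta^w=\sum_{i=1}^np_i\bigl\{\ell_F(Z_i,X_{F,i}^\top\theta_F^w)-\ell_G(Z_i,X_{G,i}^\top\theta_G^w)\bigr\}.
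\]
We set $\Delta^w=0$ if either solution fails to exist or to be unique.

Repeat this with $B$ independent sets of weights, obtaining $\Delta_1,\dots,\Delta_B$ with average $\bar\Delta$. Define
\begin{equation}\label{eq:est}
\hat\Delta=\operatorname{Re}\bar\Delta,\qquad \hat V=-\operatorname{Re}\frac1B\sum_{l=1}^B(\Delta_l-\bar\Delta)^2 .
\end{equation}
Thus $\hat V$ is the sample variance of the imaginary parts minus that of the real parts. Put
\[
\lambda_n=\frac1n+\frac{k\log n}{n^{3/2}},
\]
and choose a floor $\varsigma_n$ with $\varsigma_n/\lambda_n\to\infty$, for instance $\varsigma_n=\lambda_n\log\log n$. The statistics for the hypothesis $\Delta=\tau$ are
\[
T_n(\tau)=\frac{\hat\Delta-\tau}{\max(\hat V,\varsigma_n^2)^{1/2}},\qquad R_n(\tau)=T_n(\tau)^2 .
\]

\subsection{Asymptotic distributions and the decision rule}

The distribution and both models may change with $n$, provided that conditions A1--A5 hold with a fixed constant. The conclusions are therefore uniform over that class. Write $g=d-\Delta$ and
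\[
Y_0=\frac1n\sum_{i=1}^ng(Z_i)+\frac1{n^2}\sum_{i<j}h(Z_i,Z_j).
\]

\begin{theorem}\label{th1}
Under conditions A1--A5,
\[
\hat\Delta-\Delta=Y_0+o_P(s)+O_P(\lambda_n),\qquad \hat V=s^2+o_P(s^2)+O_P(s\lambda_n+\lambda_n^2).
\]
If $s/\lambda_n\to\infty$, then $(\hat\Delta-\Delta)/\hat V^{1/2}\to N(0,1)$ in distribution.
\end{theorem}

No bias of order $(k/n)^m$ remains, for any $m$. Since $\lambda_n=O(\sqrt k/n)$, the error is always $O_P(\sigma/\sqrt n+\sqrt k/n)$. If $\sigma^2\gg k/n$, then
\[
\hat\Delta=\frac1n\sum_{i=1}^nd(Z_i)+o_P(\sigma/\sqrt n),
\]
and the leading term is the estimator one would use if $\theta_F^*$ and $\theta_G^*$ were known.

Let $z_\alpha$ be the upper $\alpha$ quantile of the standard normal distribution function $\Phi$, with $0<\alpha<1/2$.

\begin{theorem}\label{th2}
Assume conditions A1--A5.
\begin{itemize}
\item[(i)] $\limsup P\{R_n(\Delta)>\chi^2_{1,1-\alpha}\}\le\alpha$ and $\limsup P\{T_n(\Delta)>z_\alpha\}\le\alpha$.
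\item[(ii)] If $s\ge\varsigma_n$ and $(\Delta-\tau)/s\to a\in\mathbb R$, then $T_n(\tau)\to N(a,1)$ and $R_n(\tau)\to\chi_1^2(a^2)$ in distribution.
\item[(iii)] If $(\Delta-\tau)/\max(s,\varsigma_n)\to\pm\infty$, then $T_n(\tau)\to\pm\infty$ in probability.
\end{itemize}
\end{theorem}

Theorem~\ref{th2} justifies the following rule at level $\alpha$.
\begin{itemize}
\item[(i)] If $R_n(0)\le\chi^2_{1,1-\alpha}$, declare no significant difference between the models.
\item[(ii)] Otherwise select $G$ if $\hat\Delta>0$, and $F$ if $\hat\Delta<0$.
\end{itemize}
The set $\{\tau:R_n(\tau)\le\chi^2_{1,1-\alpha}\}$ is a uniformly valid confidence interval for $\Delta$.

When $k\to\infty$ we have $\lambda_n=o(\sqrt k/n)$, so the floor can be taken to be $o(\sqrt k/n)$. If $s<\varsigma_n$, the test remains valid but may be conservative. For bounded $k$ the floor costs an arbitrarily slowly diverging factor relative to the rate $1/n$.

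\subsection{Fast implementation}

Put $\tilde c_i=\ell''(Z_i,X_i^\top\tilde\theta)$ and $\tilde H=n^{-1}\sum_i\tilde c_iX_iX_i^\top$. Let $\Pi$ be the projection of $\mathbb C$ onto the disc of radius $r_n$. Starting from $\tilde\theta$, and with $u_i=X_i^\top(\theta-\tilde\theta)$, iterate
\begin{equation}\label{eq:iter}
\theta\leftarrow\theta-\tilde H^{-1}\sum_{i=1}^np_iX_i\bigl\{\ell'(Z_i,X_i^\top\tilde\theta+\Pi u_i)+\tilde c_i(u_i-\Pi u_i)\bigr\}.
\end{equation}
By Lemma~\ref{lem:start}, with probability tending to one the iterates converge geometrically to $\theta^w$ for all $B$ sets of weights. The matrix $\tilde H$ is factorized once, and each step then costs $O(nk)$ operations. The number $B$ may diverge as slowly as one likes.

\section{Application to large models}\label{sec:app}

\subsection{Importance of a group of variables}

If $F$ is obtained from $G$ by deleting regressors, $\Delta\ge0$ measures the importance of the deleted group. The interval of Theorem~\ref{th2} is valid whether this importance is zero, small or large. One may also test $\Delta\le\tau$ for a threshold $\tau$ of practical relevance. Iteration \eqref{eq:iter} uses only sums over observations, so it gives the same answer when the data are spread over several machines.

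The floor is inactive for large groups. Suppose that $k_G>k_F$ and that the eigenvalues of $ES_GS_G^\top$ are at least $c_0>0$. The operator with kernel $h$ is then a positive operator with $k_G$ eigenvalues at least $c_0$, minus an operator of rank at most $k_F$. Weyl's inequality gives $\omega^2\ge c_0^2(k_G-k_F)$. So the chi-squared limit holds, whatever the value of $\sigma$, as soon as $c_0^2(k_G-k_F)\ge2n^2\varsigma_n^2$. This argument does not require nesting.

\subsection{Optimality of the power}

Consider the benchmark
\begin{equation}\label{eq:bench}
y=X_F^\top\beta_F+X_G^\top\beta_G+e,\qquad (X_F,X_G,e)\sim N(0,I_{2k+1}),
\end{equation}
with $\beta=(\beta_F,\beta_G)$ and $\|\beta\|\le1$. Model $F$ regresses $y$ on $X_F$ and model $G$ regresses $y$ on $X_G$, both with loss $(y-u)^2/2$. Then $\Delta=(\|\beta_G\|^2-\|\beta_F\|^2)/2$. The comparison passes from degenerate to nondegenerate as $\|\beta\|^2$ crosses $k/n$.

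\begin{theorem}\label{th3}
Let $k\to\infty$ with $k\le n/(\log n)^3$. Let $\rho_n\to0$, $a>0$ and $s_n^2=2\rho_n^2/n+k/n^2$. Take any tests whose rejection probability under \eqref{eq:bench} is at most $\alpha+o(1)$, uniformly over $\Delta\le0$. Then there are parameters $\beta_n$ with $s/s_n\to1$ and $\Delta/s_n\to a$ at which their power is at most $\Phi(a-z_\alpha)+o(1)$.

If $\varsigma_n=o(\sqrt k/n)$, the test that rejects when $T_n(0)>z_\alpha$ has power $\Phi(a-z_\alpha)+o(1)$ along every such sequence.
\end{theorem}

The competing tests may use the knowledge that \eqref{eq:bench} holds. Thus, in this benchmark, the \textsc{cwlr} test loses nothing asymptotically by being valid over the much larger class A1--A5.

\section{Examples}\label{sec:ex}

\begin{example}[Additive versus varying-coefficient models]
Take the spline models of Jiang, Jiang and Wang (2022), with squared error loss and bounded covariates. Suppose that the normalized bases have Gram matrices with eigenvalues bounded away from $0$ and $\infty$. Then $\|H^{-1/2}X\|^2=O(k)$. Suppose also that the residuals are sub-exponential with bounded conditional second moments, and that A3 holds. Theorems~\ref{th1} and~\ref{th2} then apply with up to $n/(\log n)^3$ basis functions. No lower bound on $\sigma$ is needed, so the case where both models are correct is included.
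\end{example}

\begin{example}[Logistic regression]
The loss $\log(1+e^u)-yu$ is holomorphic on $|\operatorname{Im}u|<\pi$. Its second derivative is bounded on $|\operatorname{Im}u|\le1$, and $|\eps|\le1$. If $H^{-1/2}X$ is sub-Gaussian in both models, then A1, A2 and A4 hold with the maximum likelihood estimator as starting value. Under A3 and A5, the test compares two misspecified logistic models with arbitrary overlap in their regressors.
\end{example}

\begin{example}[Failure of the trace correction]\label{ex:trace}
Let $y\sim N(0,1)$ be independent of $k$ Gaussian regressors, and use the loss $(y-u)^2/2$. Let $F$ predict zero and let $G$ use all the regressors. Then $\Delta=0$ and $s=\sqrt{k/2}/n$. The training loss of $G$ has mean $(1-k/n)/2$. With residuals $\hat e_i$ and leverages $v_i$, the usual trace correction adds $(2n)^{-1}\sum_i\hat e_i^2v_i$. Its conditional mean is
\[
\frac1{2n}\sum_iv_i(1-v_i)\le\frac{k}{2n}\Bigl(1-\frac kn\Bigr).
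\]
The corrected difference therefore has bias at least $k^2/(2n^2)$, which dominates $s$ when $k\gg n^{2/3}$.
\end{example}

\section*{Appendix: Notations and Conditions}

We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_{\psi_1}$, $\|\cdot\|_{\psi_2}$ for the sub-exponential and sub-Gaussian norms. The constant $K\ge1$ is fixed. Conditions A1, A2 and A4 apply to each model.
\begin{itemize}
\item[A1] The function $\ell(Z,\cdot)$ is real on $\mathbb R$ and holomorphic on $|\operatorname{Im}u|<2/K$. It satisfies $|\ell''(Z,u)|\le K$ for complex $u$ with $|u-\eta|\le1/K$. Also $E|\ell(Z,\eta)|<\infty$, $E\eps X=0$, and $H$ is positive definite.
\item[A2] With $\tilde X=H^{-1/2}X$, we have $\|\eps\|_{\psi_1}\le K$, $\|E(1+\eps^2)\tilde X\tilde X^\top\|\le K$, and $P\{\|\tilde X\|^2>K(k+t)\}\le e^{-t}$ for all $t>0$.
\item[A3] $Eg^4\le K\sigma^2$.
\item[A4] Either the loss is quadratic in $u$, or $P\{\max_i|X_i^\top(\tilde\theta-\theta^*)|\le r_n/2\}\to1$.
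\item[A5] $k\le n/(\log n)^3$, $B\to\infty$ and $B\le n$.
\end{itemize}

Condition A1 excludes nonsmooth losses. The last part of A2 bounds the leverage, and holds both for local bases and for sub-Gaussian designs. Some restriction on the design and the dimension is unavoidable; see M\"uller, Luo and Barber (2025). Condition A3 holds if $d$ is bounded, or has bounded variance and kurtosis. It allows $\sigma=0$.

Condition A4 serves only to identify the right root of \eqref{eq:fit}. Lemma~\ref{lem:start} verifies it for the ordinary estimator with a convex loss, when the design is sub-Gaussian or $k\le\sqrt n/\log n$. For other designs with a non-quadratic loss it remains an assumption.

\newpage
\section*{Supplementary material}
\setcounter{equation}{0}
\renewcommand{\theequation}{S.\arabic{equation}}

We state four lemmas, then prove the theorems, and finally prove the lemmas. Throughout, $n$ is large and $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $K$. Put
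\[
L=\log n,\qquad \kappa=k+L,\qquad \varrho=(\kappa L/n)^{1/2},\qquad r=r_n,\qquad\lambda=\lambda_n .
\]
By A5, $\varrho\lesssim1/L$. Also $\varrho^2/\sqrt n\lesssim\lambda$.

Lemmas~\ref{lem:conc}--\ref{lem:start} concern one model. The procedure is invariant under linear reparametrization, so we take $H=I$. Put $c=\ell''(Z,\eta)$ and
\[
\varphi_Z(u)=\ell(Z,\eta+u)-\ell(Z,\eta),\qquad A_Z(\delta)=\varphi_Z(X^\top\delta),
\]
\[
M(\delta)=\frac1n\sum_{i=1}^nw_iA_{Z_i}(\delta),\qquad Q=\frac1{n^2}\sum_{i<j}w_iw_jS_i^\top S_j .
\]
Cauchy's estimates and A1 give, for $|u|\le3r$,
\begin{equation}\label{eq:cauchy}
|\varphi_Z''(u)|+|\varphi_Z'''(u)|\lesssim1,\qquad|\varphi_Z'(u)|\lesssim1+|\eps|,\qquad|\varphi_Z(u)-\eps u|\lesssim|u|^2 .
\end{equation}

\begin{lemma}\label{lem:conc}
Assume A1, A2 and A5. Let the weights be as in \eqref{eq:w}, or all equal to one. With probability $1-O(n^{-3})$, we have $\max_i\|X_i\|^2\lesssim\kappa$, $\max_i|\eps_i|\lesssim L$ and
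\begin{equation}\label{eq:conc}
\|\nabla M(0)\|\lesssim\varrho,\qquad\|\nabla^2M(0)-I\|\lesssim\varrho,\qquad\Bigl\|\frac1n\sum_iX_iX_i^\top\Bigr\|\lesssim1 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:main}
Assume A1, A2 and A5, with weights as in \eqref{eq:w}. There is an event $\cG$ with $P(\cG^c)=o(1/n)$ on which \eqref{eq:conc} holds and $M$ has exactly one critical point $\hat\delta$ in $\{\delta:\max_i|X_i^\top\delta|\le3r\}$. On $\cG$, $\max_i|X_i^\top\hat\delta|\lesssim\varrho$. Moreover $W=M(\hat\delta)+Q$ satisfies
\[
E|W|^21_{\cG}\lesssim\varrho^4/n .
\]
\end{lemma}

\begin{lemma}\label{lem:start}
Assume A1, A2 and A5.
\begin{itemize}
\item[(i)] Under A4, with probability tending to one, the following hold for all $B$ sets of weights: $\theta^w=\theta^*+\hat\delta$, and \eqref{eq:iter} is a contraction with this fixed point.
\item[(ii)] Suppose that the loss is convex, and that either $\|v^\top\tilde X\|_{\psi_2}\le K$ for all unit vectors $v$, or $k\le\sqrt n/L$. Then the minimizer of the empirical loss satisfies A4.
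\end{itemize}
\end{lemma}

For the last lemma write $g_i=g(Z_i)$, $h_{ij}=h(Z_i,Z_j)$, $\mathbf Z=(Z_1,\dots,Z_n)$ and
\[
Y=\frac1n\sum_iw_ig_i+\frac1{n^2}\sum_{i<j}w_iw_jh_{ij},\qquad V_0=-E\{(Y-Y_0)^2\mid\mathbf Z\}.
\]

\begin{lemma}\label{lem:poly}
Assume A1--A3.
\begin{itemize}
\item[(i)] $E(Y\mid\mathbf Z)=Y_0$, $E|Y|^2\le16s^2$ and $E|Y|^4\lesssim s^4+\lambda^4$.
\item[(ii)] $V_0$ is real, and $V_0=s^2+O_P(s^2/n+s\lambda+\lambda^2)$.
\item[(iii)] If $s/\lambda\to\infty$, then $Y_0/s\to N(0,1)$ in distribution.
\end{itemize}
\end{lemma}

\paragraph{Proof of Theorem~\ref{th1}.}
Mark quantities computed from the $l$th set of weights by a subscript $l$, and let $\bar w_l$ be the average of those weights. Since $B\le n$, the events of Lemmas~\ref{lem:main} and~\ref{lem:start}(i) hold for both models and all $l$ with probability tending to one. We have $Y=n^{-1}\sum_iw_ig_i+Q_G-Q_F$, so on these events
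\[
\Delta_l-\Delta=(Y_l+W_{F,l}-W_{G,l})/\bar w_l .
\]
Hoeffding's inequality gives $\max_l|\bar w_l-1|=O_P(\sqrt{L/n})$. By Lemmas~\ref{lem:main} and~\ref{lem:poly}(i),
\[
\frac1B\sum_l|Y_l|^2=O_P(s^2),\qquad\frac1B\sum_l|\Delta_l-\Delta-Y_l|^2=o_P(s^2)+O_P(\lambda^2).
\]
By the Cauchy--Schwarz inequality, we may replace $\Delta_l-\Delta$ by $Y_l$ in \eqref{eq:est} at the cost of the errors stated in the theorem.

Given $\mathbf Z$, the $Y_l$ are iid with mean $Y_0$, and $(Y_l-Y_0)^2$ has mean $-V_0$. Lemma~\ref{lem:poly}(i) and Chebyshev's inequality give
\[
\bar Y=Y_0+O_P(B^{-1/2}s),\qquad-\frac1B\sum_l(Y_l-\bar Y)^2=V_0+O_P\{B^{-1/2}(s^2+\lambda^2)\}.
\]
Parts (ii) and (iii) of Lemma~\ref{lem:poly} complete the proof. \hfill$\diamond$

\paragraph{Proof of Theorem~\ref{th2}.}
Put $\bar s=\max(s,\varsigma_n)$, so that $\lambda=o(\bar s)$. By Theorem~\ref{th1},
\[
\max(\hat V,\varsigma_n^2)=\bar s^2\{1+o_P(1)\},\qquad\hat\Delta-\Delta=Y_0+o_P(\bar s).
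\]
Parts (ii) and (iii) follow from Lemma~\ref{lem:poly}(iii) and $EY_0^2\le s^2$.

For (i), pass to a subsequence along which $s/\bar s\to\gamma\in[0,1]$. If $\gamma>0$, then $s/\lambda\to\infty$ and $T_n(\Delta)\to N(0,\gamma^2)$. If $\gamma=0$, then $T_n(\Delta)\to0$ in probability. In either case both limiting rejection probabilities are at most $\alpha$. \hfill$\diamond$

\paragraph{Proof of Theorem~\ref{th3}.}
Put $U_F=X_F^\top\beta_F$ and $U_G=X_G^\top\beta_G$. The residuals of $F$ and $G$ are $e+U_G$ and $e+U_F$, so $d=e(U_G-U_F)+(U_G^2-U_F^2)/2$. Direct calculation gives
\begin{align*}
\sigma^2&=\|\beta\|^2+(\|\beta_F\|^4+\|\beta_G\|^4)/2,\\
\omega^2&=k(1+\|\beta_F\|^2)^2+k(1+\|\beta_G\|^2)^2-2\|\beta_F\|^2\|\beta_G\|^2 .
\end{align*}
Hence $s^2=\{1+o(1)\}(\|\beta\|^2/n+k/n^2)$ when $\|\beta\|\to0$. Conditions A1, A2 and A4 are immediate. Condition A3 holds because $d$ is a quadratic polynomial in Gaussian variables. The last assertion now follows from Theorem~\ref{th2}(ii).

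For the lower bound we use Gaussian mixtures, as is usual in signal detection (Ingster and Suslina, 2003). Fix a unit vector $v$. For bounded $u$, let $\pi_u$ make $\beta_F\sim N(\mu_-v,t_-I)$ and $\beta_G\sim N(\mu_+v,t_+I)$ independent, where
\[
\mu_\pm=\rho_n\Bigl(1\pm\frac u{ns_n}\Bigr),\qquad t_\pm=\frac{k^{-1/4}}n\pm\frac u{n^2s_n}.
\]
Since $ns_n\ge\sqrt k$, we have $t_\pm=\{1+o(1)\}k^{-1/4}/n$. Under $\pi_u$ the mean of $\Delta$ is $us_n$, and $\|\beta_F\|^2$ and $\|\beta_G\|^2$ have standard deviations $O(k^{-1/8}s_n)$. Put $\gamma_n=k^{-1/16}$. On a set of prior probability tending to one,
\[
|\Delta/s_n-u|\le\gamma_n,\qquad\|\beta\|=o(1),\qquad s/s_n=1+o(1).
\]
Take $u_0=-\gamma_n$ and $u_1=a+\gamma_n$. The given tests then have size at most $\alpha+o(1)$ under the mixture $\pi_{u_0}$.

Let $\mathbf X$ be the $n\times2k$ design matrix. Since $k=o(n)$, $\|\mathbf X^\top\mathbf X/n-I\|\to0$ in probability. Given $\mathbf X$, the least squares estimator of $\beta$ is sufficient. Under $\pi_u$ it is Gaussian, with the prior mean and with covariance equal to the prior covariance plus $(\mathbf X^\top\mathbf X)^{-1}$. This covariance is $\{I+o_P(1)\}/n$ in operator norm.

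After an affine change of variables, the two mixtures become $N(0,I)$ and $N\{m,I+\operatorname{diag}(b_j)\}$, where
\[
\|m\|^2=\{1+o_P(1)\}\frac{2a^2\rho_n^2}{ns_n^2},\qquad|b_j|=\{1+o_P(1)\}\frac a{ns_n}\quad\text{uniformly in }j\le2k .
\]
Thus $\max_j|b_j|\to0$ and $\|m\|^2+\sum_jb_j^2/2\to a^2$. Under the first mixture the log-likelihood ratio is
\[
\sum_j\{m_jx_j+b_j(x_j^2-1)/2\}-a^2/2+o_P(1),
\]
with $x_j$ iid standard normal. It converges to $N(-a^2/2,a^2)$. By the Neyman--Pearson lemma and Le Cam's third lemma, the average power under $\pi_{u_1}$ is at most $\Phi(a-z_\alpha)+o(1)$. The same bound therefore holds at some $\beta_n$ in the set above. \hfill$\diamond$

\paragraph{Proof of Lemma~\ref{lem:conc}.}
We first reduce to a finite support. Let $P'$ be the empirical distribution of $n^{10}$ independent copies of $Z$, and draw the sample from $P'$. Given that no index is drawn twice, the sample has its original law. So the expectation of any $[0,1]$-valued function of the sample and weights changes by at most $n^{-8}$.

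With probability $1-O(n^{-3})$, every atom of $P'$ satisfies $\|X\|^2\lesssim\kappa$ and $|\eps|\lesssim L$, and
\begin{equation}\label{eq:ghost}
\|P'S\|\le n^{-2},\qquad\|P'cXX^\top-I\|\le n^{-2},\qquad\|P'(1+\eps^2)XX^\top\|+P'\eps^4\lesssim1 .
\end{equation}
The bounds at the atoms follow from A2 and a union bound. Those in \eqref{eq:ghost} follow from Chebyshev's inequality in the Frobenius norm, because each variance is $O(k^2n^{-10})$. We condition on such a $P'$.

Put $\bar A=P'A_Z$ and, for $0\le j\le n$,
\[
M_j=\frac1n\sum_{i\le j}w_iA_{Z_i}+\Bigl(1-\frac jn\Bigr)\bar A,\qquad\bar S_j=\frac1n\sum_{i\le j}w_iS_i .
\]
Then $M_0=\bar A$ and $M_n=M$. Let $\cE_j$ be the event
\[
\|\bar S_j\|\le C\varrho,\qquad\|\nabla^2M_j(0)-I\|\le C\varrho,\qquad\Bigl\|\frac1n\sum_{i\le j}X_iX_i^\top\Bigr\|\le C .
\]
We use the matrix Bernstein inequality (Tropp, 2015, Theorem 6.1.1) in the following form. A sum of independent centered matrices of dimension at most $n$, each of norm at most $a$ and with total variance at most $v$, has norm $O(\sqrt{vL}+aL)$ with probability $1-n^{-5}$.

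For the two matrix sums, $a\lesssim\kappa/n$ and $v\lesssim\kappa/n$. For $\bar S_j$, $a\lesssim\sqrt\kappa L/n$ and $v\lesssim\kappa/n$. All three deviations are $O(\varrho)$. So for a suitable $C$, all the events $\cE_j$ hold with probability $1-O(n^{-4})$. The case $j=n$ gives the lemma. \hfill$\diamond$

\paragraph{Proof of Lemma~\ref{lem:main}.}
We continue to sample from $P'$. Let $\|\delta\|_\infty$ be the maximum of $|X(z)^\top\delta|$ over the atoms $z$, so that $\|\delta\|_\infty\lesssim\sqrt\kappa\|\delta\|$. Put $\cD=\{\delta:\|\delta\|_\infty\le3r\}$, a convex set.

The function $M_j$ is the integral of $A_z$ against a complex measure. The modulus of this measure is at most $\nu_j$, defined as $P'$ plus a mass $2/n$ at each of $Z_1,\dots,Z_j$. On $\cE_j$ we have $\|\nu_jXX^\top\|\lesssim1$. By \eqref{eq:cauchy}, it follows that $\|\nabla^2M_j-I\|\lesssim r$ throughout $\cD$.

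We use the following consequence of the contraction principle. Let $N$ be holomorphic with $\|\nabla^2N-I\|\le1/2$ on $\cD$. Then
\[
\|\nabla N(\delta)-\nabla N(\delta')\|\ge\|\delta-\delta'\|/2\qquad(\delta,\delta'\in\cD),
\]
so $N$ has at most one critical point in $\cD$. If the ball of radius $2\|\nabla N(\delta)\|$ about $\delta$ lies in $\cD$, that ball contains a critical point. The critical value then differs from $N(\delta)$ by $O(\|\nabla N(\delta)\|^2)$.

\emph{Step 1: the path.} By \eqref{eq:ghost}, $M_0$ has a critical point $\delta_0$ with $\|\delta_0\|\le2n^{-2}$. We define $\delta_j$ recursively. Call $j$ \emph{good} if $\cE_j$ holds and $\|\delta_j\|_\infty\le C_1\varrho$, where $C_1\ge1$ is chosen in Step~3. The index $0$ is good. Steps 1--3 use the second requirement only through $\|\delta_j\|_\infty\le r$, so their constants do not depend on $C_1$.

Suppose that $j-1$ is good. Comparing $\delta_{j-1}$ with $0$ gives $\|\delta_{j-1}\|\lesssim\varrho$. Hence
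\[
\|\nabla\bar A(\delta_{j-1})\|\lesssim\varrho,\qquad|\bar A(\delta_{j-1})|\lesssim\varrho^2 .
\]
For an atom $z$ and complex numbers $|w|<3$ and $|a|<\sqrt n$, consider the function $M_{j-1}+(wA_z-a\bar A)/n$. Its Hessian on $\cD$ is $I+O(r+\kappa/n+n^{-1/2})$. Bounding its gradient at $\delta_{j-1}$ by \eqref{eq:cauchy}, we obtain a unique critical point $\delta(z,w,a)\in\cD$, with
\begin{equation}\label{eq:step}
\begin{aligned}
\|\delta(z,w,a)-\delta_{j-1}\|&\lesssim\frac{|w|\sqrt\kappa\,(1+|\eps(z)|)+|a|\varrho}n,\\
\|\delta(z,w,a)-\delta_{j-1}\|_\infty&\lesssim\varrho^2 .
\end{aligned}
\end{equation}
The second bound follows from the first, and it shows that the required ball lies in $\cD$. By the implicit function theorem, this point depends holomorphically on the masses placed on the atoms.

Put $\delta_j=\delta(Z_j,w_j,1)$, which is the critical point of $M_j$. Put $e_j=\delta_j-\delta_{j-1}$ and $U_j=M_j(\delta_j)$. Let $J$ be the first index that is not good, with $J=n+1$ if there is none. Below we take $j\le\min(J,n)$, and $E_{j-1}$ denotes expectation given the first $j-1$ observations and weights.

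\emph{Step 2: the drift.} Fix the regressor $X_0$ of an atom. Let $f(z,w,a)$ be either $X_0^\top\delta(z,w,a)$ or the corresponding critical value. Then $f_0(a)=f(z,0,a)$ does not depend on $z$.

By \eqref{eq:w}, averaging $f(z,w,1)$ over $w$ gives $f_0(1)+\partial_wf(z,0,1)$. A directional derivative is linear in its direction, and $P'A_z=\bar A$. So the $P'$-average of $\partial_wf(z,0,1)$ equals $-f_0'(1)$. Therefore
\[
E_{j-1}f(Z_j,w_j,1)-f_0(0)=f_0(1)-f_0'(1)-f_0(0)=-\int_0^1af_0''(a)\,da .
\]
On the disc $|a|<\sqrt n$, the quantity $|f_0(a)-f_0(0)|$ is $O(\varrho^2)$ for the first choice of $f$, by \eqref{eq:step}. For the second choice it is
\[
O\bigl\{|a|\varrho^2/n+(|a|\varrho/n)^2\bigr\}=O(\varrho^2/\sqrt n).
\]
Cauchy's estimate for $f_0''$ on $[0,1]$ divides these bounds by $n$. Thus
\begin{equation}\label{eq:drift}
|E_{j-1}X_0^\top e_j|\lesssim\varrho^2/n,\qquad|E_{j-1}(U_j-U_{j-1})|\lesssim\varrho^2n^{-3/2}.
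\end{equation}

\emph{Step 3: the path stays good.} Let $v_j$ be the maximum over atoms of $E_{j-1}|X_0^\top e_j|^2$. We show that $v_j\lesssim\kappa/n^2$.

Put $\mathcal H=\nabla^2M_{j-1}(\delta_{j-1})$ and $x=\mathcal H^{-1}X_0$. The vector $x$ is determined by the past, and $\|x\|^2\lesssim\kappa$. The matrix $\mathcal H$ is symmetric, so the equation $\nabla M_j(\delta_j)=0$ gives
\[
-X_0^\top e_j=\frac{w_j}n\,x^\top X_j\,\varphi_{Z_j}'(X_j^\top\delta_j)-\frac1n\,x^\top\nabla\bar A(\delta_j)+x^\top\mathcal R,
\]
where $\mathcal R=\nabla M_{j-1}(\delta_j)-\mathcal He_j$. By \eqref{eq:cauchy} and \eqref{eq:ghost}, the first two terms have conditional second moment $O(\kappa/n^2)$.

For the third term, \eqref{eq:cauchy} gives $|x^\top\mathcal R|\lesssim\nu_{j-1}(|x^\top X|\,|X^\top e_j|^2)$. By the Cauchy--Schwarz inequality,
\[
|x^\top\mathcal R|^2\lesssim\|e_j\|^2\,\nu_{j-1}\bigl(|x^\top X|^2|X^\top e_j|^2\bigr).
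\]
By \eqref{eq:step}, $\|e_j\|^2\lesssim\kappa L^2/n^2$. The measure $\nu_{j-1}$ is determined by the past and is supported on the atoms. Hence
\[
E_{j-1}|x^\top\mathcal R|^2\lesssim(\kappa L^2/n^2)\,\kappa v_j=\varrho^4v_j .
\]
So $v_j\lesssim\kappa/n^2+\varrho^4v_j$. Since $v_j$ is finite and $\varrho\to0$, the claim follows.

The stopped process $X_0^\top(\delta_{j\wedge J}-\delta_0)$ is therefore the sum of a drift of size $O(\varrho^2)$ and a martingale. The martingale has increments $O(\varrho^2)$ and predictable variation $O(\kappa/n)$. Apply the inequality of Freedman (1975) to its real and imaginary parts. With probability $1-n^{-13}$, its maximum is
\[
O(\sqrt{\kappa L/n}+\varrho^2L)=O(\varrho).
\]
A union bound over the $n^{10}$ atoms shows that $\max_{j\le n}\|\delta_{j\wedge J}\|_\infty\le C_2\varrho$ with probability $1-n^{-3}$. The constant $C_2$ does not depend on $C_1$. Take $C_1=\max(C_2,1)$. Together with the bound for the events $\cE_j$, this gives $P(J\le n)\lesssim n^{-3}$.

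\emph{Step 4: the value.} Put $W_j=U_j+n^{-2}\sum_{i<i'\le j}w_iw_{i'}S_i^\top S_{i'}$. Then $|W_0|\lesssim n^{-4}$. With $u=X_j^\top\delta_{j-1}$,
\[
W_j-W_{j-1}=\frac{w_j}n\bigl\{\varphi_{Z_j}(u)+S_j^\top\bar S_{j-1}\bigr\}-\frac1n\bar A(\delta_{j-1})+O(\|e_j\|^2).
\]
Here $|u|\lesssim\varrho$, because $j-1$ is good. Also $\|e_j\|^2\lesssim\varrho^2(1+\eps_j^2)/n$ by \eqref{eq:step}. Using \eqref{eq:cauchy},
\[
|W_j-W_{j-1}|\lesssim\frac1n\bigl\{|S_j^\top(\delta_{j-1}+\bar S_{j-1})|+\varrho^2(1+\eps_j^2)\bigr\}.
\]
Expanding the equation $\nabla M_{j-1}(\delta_{j-1})=0$ about zero gives
\[
\|\delta_{j-1}+\bar S_{j-1}\|\lesssim n^{-2}+(\varrho+\|\delta_{j-1}\|_\infty)\|\delta_{j-1}\|\lesssim\varrho^2 .
\]
Hence $E_{j-1}|W_j-W_{j-1}|^2\lesssim\varrho^4/n^2$, by \eqref{eq:ghost}. By \eqref{eq:drift} and $\|P'S\|\le n^{-2}$, we also have $|E_{j-1}(W_j-W_{j-1})|\lesssim\varrho^2n^{-3/2}$. Splitting $W_{n\wedge J}$ into its drift and its martingale part yields
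\[
E|W_{n\wedge J}|^2\lesssim\varrho^4/n .
\]

Finally, let $\cG$ be the event that \eqref{eq:conc} holds, that $M$ has a critical point $\hat\delta$ with $\max_i|X_i^\top\hat\delta|\le C_1\varrho$, and that $|W|\le1$. Under \eqref{eq:conc}, the Hessian of $M$ is $I+O(r)$ on the convex set $\{\max_i|X_i^\top\delta|\le3r\}$. So the critical point is unique there, and $\cG$ and $W$ depend only on the sample and weights.

If $J>n$, then $\hat\delta=\delta_n$ and $W=W_n$. Since $n^{-3}\lesssim\varrho^4/n$, Markov's inequality gives
\[
P(\cG^c)+E|W|^21_{\cG}\lesssim\varrho^4/n=o(1/n)
\]
under sampling from $P'$. Both terms are expectations of $[0,1]$-valued functions, so the bound carries over to the original sample. \hfill$\diamond$

\paragraph{Proof of Lemma~\ref{lem:start}.}
(i) Work on the intersection of the events $\cG$ for all $B$ sets of weights, the event of Lemma~\ref{lem:conc} with unit weights, the event in A4, and the event $\max_l|\bar w_l-1|\le r$. Its probability tends to one.

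For a non-quadratic loss, the constraint set in \eqref{eq:fit} contains $\theta^*+\hat\delta$. It is contained in $\{\theta:\max_i|X_i^\top(\theta-\theta^*)|\le3r\}$. So $\theta^w=\theta^*+\hat\delta$. For a quadratic loss, the same conclusion follows from the invertibility of $\nabla^2M$.

By \eqref{eq:cauchy} and \eqref{eq:conc}, both $\tilde H$ and $\sum_ip_i\tilde c_iX_iX_i^\top$ equal $I+O(r)$. The map
\[
u\mapsto\ell'(Z_i,X_i^\top\tilde\theta+\Pi u)-\tilde c_i\Pi u
\]
has Lipschitz constant $O(r)$, and it is constant for a quadratic loss. Therefore \eqref{eq:iter} is a contraction with factor $O(r)$, and $\theta^w$ is its fixed point.

(ii) We use a leave-one-out argument as in El Karoui et al.\ (2013). Work on the event of Lemma~\ref{lem:conc} with unit weights. For real $\delta$ put
\[
\Gamma(\delta)=\delta-\frac1n\sum_iX_i\bigl\{\varphi_{Z_i}'(\Pi X_i^\top\delta)+c_i(X_i^\top\delta-\Pi X_i^\top\delta)\bigr\}.
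\]
Let $\Gamma^{(i)}$ omit the $i$th term. Omitting a term changes the quantities in \eqref{eq:conc} by $O(\varrho)$. So all these maps are contractions with factor at most $1/2$, and their fixed points $\delta$ and $\delta^{(i)}$ have norm at most $C\varrho$. Set $\delta^{(i)}=0$ whenever $\Gamma^{(i)}$ lacks these two properties. Then $\delta^{(i)}$ is independent of $Z_i$.

If $k\le\sqrt n/L$, then $\max_i|X_i^\top\delta|\lesssim\sqrt\kappa\varrho\lesssim L^{-1/2}$. If the design is sub-Gaussian, then $u_i=X_i^\top\delta^{(i)}$ satisfies $\max_i|u_i|\lesssim\varrho\sqrt L$ with probability tending to one. Moreover
\[
\|\delta-\delta^{(i)}\|\le2\|\Gamma(\delta^{(i)})-\Gamma^{(i)}(\delta^{(i)})\|\lesssim\sqrt\kappa\,(L+|u_i|)/n .
\]
So again $\max_i|X_i^\top\delta|\lesssim L^{-1/2}$.

In both cases this bound is below $r/2$, so the projection is inactive. Then $\theta^*+\delta$ is a critical point of the convex empirical loss, with positive definite Hessian. It is therefore the unique minimizer. \hfill$\diamond$

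\paragraph{Proof of Lemma~\ref{lem:poly}.}
Put $D(z)=\|S_F(z)\|^2+\|S_G(z)\|^2$. By A1 and A2, the kernel $h$ is degenerate and has operator norm $O(1)$ on $L^2$. Also
\[
E(h_{12}^2\mid Z_1)\lesssim D(Z_1),\qquad ED^2\lesssim k^2,\qquad Eh_{12}^4\lesssim k^4 .
\]
Put $m(z)=Eg(Z)h(Z,z)$ and $h_2(z,z')=Eh(Z,z)h(Z,z')$. Then $m$ is centered and $h_2$ is degenerate, with
\[
Em^2\lesssim\sigma^2,\qquad Eh_2(Z_1,Z_2)^2\lesssim\omega^2,\qquad Eh_2(Z_1,Z_1)^2\lesssim k^2 .
\]
Every error below is bounded by a multiple of
\[
\Lambda=\frac{\sigma^2}{n^3}+\frac{\omega^2}{n^4}+\frac{k^2}{n^5}+\frac{k^4}{n^6}\lesssim s^2\lambda^2+\lambda^4 .
\]

(i) and (iii). The identity $E(Y\mid\mathbf Z)=Y_0$ follows from $Ew=1$. Now fix any weights of modulus at most $2$. Then $Y$ is the sum of the martingale differences
\[
\xi_j=w_j\Bigl(\frac{g_j}n+\frac1{n^2}\sum_{i<j}w_ih_{ij}\Bigr),
\]
and orthogonality gives $E|Y|^2\le16s^2$. By Rosenthal's inequality given $Z_j$, together with A3,
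\[
\sum_jE|\xi_j|^4\lesssim\frac{Eg^4}{n^3}+\frac{n^2ED^2+nEh_{12}^4}{n^7}\lesssim\Lambda .
\]
The predictable variation is
\[
\sum_j|w_j|^2\Bigl\{\frac{\sigma^2}{n^2}+\frac2{n^3}\sum_{i<j}\operatorname{Re}(w_i)\,m(Z_i)+\frac1{n^4}\sum_{i,i'<j}w_i\overline{w_{i'}}\,h_2(Z_i,Z_{i'})\Bigr\}.
\]
Its variance is $O(\sigma^2/n^3+\omega^2/n^4+k^2/n^5)=O(\Lambda)$. Rosenthal's inequality for martingales gives $E|Y|^4\lesssim s^4+\Lambda$, which proves (i).

With unit weights, the mean of the predictable variation is $s^2\{1+O(1/n)\}$. If $s/\lambda\to\infty$, then $\Lambda=o(s^4)$, and the martingale central limit theorem gives (iii). Both martingale results are in Hall and Heyde (1980).

(ii) Put $\zeta_i=w_i-1$, so that $E\zeta_i=0$ and $E\zeta_i^2=-1$. With $\psi_i=g_i/n+n^{-2}\sum_{j\ne i}h_{ij}$,
\[
Y-Y_0=\sum_i\zeta_i\psi_i+\frac1{n^2}\sum_{i<j}\zeta_i\zeta_jh_{ij}.
\]
Hence $V_0=\sum_i\psi_i^2-n^{-4}\sum_{i<j}h_{ij}^2$, which is real. Expanding the squares,
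\[
V_0=\frac1{n^2}\sum_ig_i^2+\frac2{n^3}\sum_{i\ne j}g_ih_{ij}+\frac1{n^4}\sum_{i,j,j'\ \mathrm{distinct}}h_{ij}h_{ij'}+\frac1{n^4}\sum_{i<j}h_{ij}^2 .
\]
The mean is $\sigma^2/n+(n-1)\omega^2/(2n^3)$. By Hoeffding's decomposition, the variances of the four sums are at most constant multiples of
\[
\frac{\sigma^2}{n^3},\qquad\frac{\sigma^2}{n^3}+\frac{\sigma k}{n^4},\qquad\frac{\omega^2}{n^4}+\frac{k^2}{n^5},\qquad\frac{k^2}{n^5}+\frac{k^4}{n^6},
\]
respectively. The second uses $Eg_1^2h_{12}^2\lesssim(Eg^4ED^2)^{1/2}\lesssim\sigma k$. Since $2\sigma k/n^4\le\sigma^2/n^3+k^2/n^5$, each variance is $O(\Lambda)$. Chebyshev's inequality proves (ii). \hfill$\diamond$

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

Bayle, A., Janson, L. and Mackey, L. (2026). The relative instability of model comparison with cross-validation. \emph{Proc. ICML}. arXiv:2508.04409.

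Cox, D. R. (1961). Tests of separate families of hypotheses. \emph{Proc. Fourth Berkeley Symp.} 1, 105--123.

Efron, B. and Stein, C. (1981). The jackknife estimate of variance. \emph{Ann. Statist.} 9, 586--596.

El Karoui, N., Bean, D., Bickel, P. J., Lim, C. and Yu, B. (2013). On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci.} 110, 14557--14562.

Freedman, D. A. (1975). On tail probabilities for martingales. \emph{Ann. Probab.} 3, 100--118.

Hahn, J., Liao, Z., Menzel, K. and Vuong, Q. (2026). Model selection in panel data models: a generalization of the Vuong test. arXiv:2601.22354.

Hall, P. and Heyde, C. C. (1980). \emph{Martingale Limit Theory and Its Application}. Academic Press.

Ingster, Yu. I. and Suslina, I. A. (2003). \emph{Nonparametric Goodness-of-Fit Testing under Gaussian Models}. Springer.

Jiang, J., Jiang, X. and Wang, H. (2022). Nonnested model selection based on empirical likelihood. arXiv preprint.

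Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. \emph{Ann. Statist.} 50, 2386--2415.

Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. \emph{Adv. Neural Inf. Process. Syst.} 31.

Liao, Z. and Shi, X. (2020). A nondegenerate Vuong test and post selection confidence intervals for semi/nonparametric models. \emph{Quant. Econ.} 11, 983--1017.

Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.

Matsushita, Y. and Otsu, T. (2021). Jackknife empirical likelihood: small bandwidth, sparse network and high-dimensional asymptotics. \emph{Biometrika} 108, 661--674.

Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.

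M\"uller, M. M., Luo, Y. and Barber, R. F. (2025). Are all models wrong? Fundamental limits in distribution-free empirical model falsification. arXiv:2502.06765.

Novick, S. J. and Stefanski, L. A. (2002). Corrected score estimation via complex variable simulation extrapolation. \emph{J. Amer. Statist. Assoc.} 97, 472--481.

Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. \emph{Ann. Statist.} 16, 356--366.

Schennach, S. M. and Wilhelm, D. (2017). A simple parametric model selection test. \emph{J. Amer. Statist. Assoc.} 112, 1663--1674.

Shi, X. (2015). A nondegenerate Vuong test. \emph{Quant. Econ.} 6, 85--121.

Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods} 18, 4335--4358.

Stefanski, L. A. and Cook, J. R. (1995). Simulation-extrapolation: the measurement error jackknife. \emph{J. Amer. Statist. Assoc.} 90, 1247--1256.

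Sur, P., Chen, Y. and Cand\`es, E. J. (2019). The likelihood ratio test in high-dimensional logistic regression is asymptotically a rescaled chi-square. \emph{Probab. Theory Related Fields} 175, 487--558.

Tropp, J. A. (2015). An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.} 8, 1--230.

Vuong, Q. H. (1989). Likelihood ratio tests for model selection and non-nested hypotheses. \emph{Econometrica} 57, 307--333.
}

\end{document}
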